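\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ham}{\operatorname{Ham}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Hofer-Zehnder capacity of thin neighborhoods]
{The Hofer-Zehnder capacity of thin neighborhoods in arbitrary symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact subset of any symplectic manifold has neighborhoods of arbitrarily small ($\pi_1$-sensitive) Hofer-Zehnder capacity, provided it contains no closed coisotropic subset. For the $\varepsilon$-neighborhood of a closed submanifold we determine exactly when the capacity is $o(\varepsilon)$. We also show that it has the precise order $\varepsilon^{r/(r-1)}$ when iterated Poisson brackets of length $r$ are needed, and suffice, to detect at every point that the submanifold is not coisotropic. The proofs use no virtual moduli cycles.
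\end{abstract}

\maketitle

\section{Introduction and results}

An upper bound for the Hofer-Zehnder capacity of a neighborhood of a compact set forces closed Hamiltonian orbits near that set. This leads to the following question.

\begin{question}\label{q:1.1}
Which compact subsets of a symplectic manifold have neighborhoods of small ($\pi_1$-sensitive) Hofer-Zehnder capacity? How fast does the capacity decay as the neighborhood shrinks?
\end{question}

Following work in \cite{CGK,Ke1}, Lu \cite{Lu} treated closed symplectic submanifolds of arbitrary symplectic manifolds. By means of Gromov-Witten invariants he showed that a model tube of small radius $\varepsilon$ has capacity $\pi\varepsilon^2$.

Results on other sets go through displacement and restrict the ambient manifold. Schlenk \cite{Sc} bounded the capacity by the stable displacement energy in tame manifolds. Sharp energy-capacity inequalities are due to Usher \cite{U2} for closed manifolds and to Sugimoto \cite{Su} for convex ones. By theorems of Polterovich \cite{Po}, Laudenbach and Sikorav \cite{LS} and G\"urel \cite{Gu}, Schlenk's bound applies to connected non-Lagrangian submanifolds of half dimension and to nowhere coisotropic submanifolds. For the latter, Cant and Zhang \cite{CZ} proved that the spectral capacity vanishes, in semiconvex and strongly semipositive manifolds. Usher \cite{U3,U4} found a much larger class of sets, called weightless, whose displacement energy is zero if they are displaceable. We shall need neither displaceability nor any condition on the ambient manifold, and we obtain sharp rates.

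To state the results we fix some notation. Let $(M,\omega)$ be a symplectic manifold of dimension $2n$ without boundary. Our conventions are $\omega(\cdot,X_H)=dH$ and $\{F,G\}=dG(X_F)$, and $\phi_H^t$ is the flow of $X_H$. For an open set $U\subset M$, a function $H\in C_c^\infty(U)$ is \emph{$0$-admissible} if
\begin{itemize}
\item[(a)] $H\ge0$, and $H=\max H$ on a nonempty open set;
\item[(b)] no nonconstant periodic solution of $\dot x=X_H(x)$ of period less than $1$ is contractible in $M$.
\end{itemize}
The supremum of $\max H$ over these functions is $c^\circ_{HZ}(U,M)$. Excluding all nonconstant solutions of period less than $1$ gives $c_{HZ}(U)$ instead. With $\mathcal W_G$ the Gromov width, and for open sets $U\subset M'\subset M$,
\begin{equation}\label{e:1.1}
\mathcal W_G(U)\le c_{HZ}(U)\le c^\circ_{HZ}(U,M)\le c^\circ_{HZ}(U,M').
\end{equation}
The intrinsic capacity $c^\circ_{HZ}(U)=c^\circ_{HZ}(U,U)$ of \cite{Lu} equals $c^\circ_{HZ}(U,M)$ when $U\hookrightarrow M$ is $\pi_1$-injective.

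We call a closed set $S\subset M$ \emph{coisotropic} if it is preserved by the flow of every function in $C_c^\infty(M)$ that vanishes on $S$. For submanifolds this is the usual notion. A submanifold $B$ is \emph{nowhere coisotropic} if $(T_xB)^\omega\not\subset T_xB$ for all $x\in B$.

\begin{theorem}\label{th:1.2}
Let $K$ be a compact subset of any symplectic manifold $(M,\omega)$, and suppose that $K$ contains no nonempty closed coisotropic subset. Then for every $\epsilon>0$ there is an open neighborhood $U$ of $K$ with $c^\circ_{HZ}(U,M)<\epsilon$. The hypothesis holds whenever $K$ is covered by countably many nowhere coisotropic submanifolds.
\end{theorem}

Examples are compact parts of immersed symplectic submanifolds, and of complex analytic subsets of K\"ahler manifolds, of positive codimension.

For the rates, let $f=(f_1,\dots,f_k):M\to\R^k$ be smooth, with $\{|f|\le\varepsilon_0\}$ compact for some $\varepsilon_0>0$. Put
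\[
K=f^{-1}(0)\ne\emptyset,\qquad U_\varepsilon=\{|f|<\varepsilon\}.
\]
We attach two numbers to $x\in K$. Its \emph{type} $r(x)\in\{2,3,\dots,\infty\}$ is the least length $l$ of a bracket $\{f_{i_1},\{f_{i_2},\dots,f_{i_l}\}\cdots\}$ that is nonzero at $x$. Its \emph{exit time} is
\begin{equation}\label{e:1.2}
T(x)=\inf\bigl\{|t_1|+\dots+|t_m|\;\big|\;\phi_{f_{i_m}}^{t_m}\circ\cdots\circ\phi_{f_{i_1}}^{t_1}(x)\notin K\bigr\}\in[0,\infty].
\end{equation}
Only the flows near $K$ matter in \eqref{e:1.2}. Let $r(f)$ and $T(f)$ be the suprema of these numbers over $K$. Our main result is the following.

\begin{theorem}\label{th:1.3}
Let $(M,\omega)$ be any symplectic manifold, and let $c(\varepsilon)$ be any one of $\mathcal W_G(U_\varepsilon)$, $c_{HZ}(U_\varepsilon)$ and $c^\circ_{HZ}(U_\varepsilon,M)$.
\begin{itemize}
\item[(i)] If $r=r(f)<\infty$, there is $C>0$ such that, for all small $\varepsilon$,
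\begin{equation}\label{e:1.3}
C^{-1}\varepsilon^{r/(r-1)}\le c(\varepsilon)\le C\varepsilon^{r/(r-1)}.
\end{equation}
If $r(f)=\infty$, then $c(\varepsilon)/\varepsilon^\alpha\to\infty$ as $\varepsilon\to0$ for every $\alpha>1$.
\item[(ii)] With a constant $C_n$ depending only on $n$,
\[
\limsup_{\varepsilon\to0}c(\varepsilon)/\varepsilon\le C_nT(f).
\]
\item[(iii)] If $T(f)>0$, then $\liminf_{\varepsilon\to0}c(\varepsilon)/\varepsilon>0$.
\end{itemize}
In particular, $c(\varepsilon)=o(\varepsilon)$ if and only if $T(f)=0$.
\end{theorem}

For a closed submanifold $B\subset M$, let $B_\varepsilon$ be its open $\varepsilon$-neighborhood in some Riemannian metric. Let $r(B)$ be the least $r$ such that, at each point of $B$, some bracket of length at most $r$ of functions vanishing on $B$ is nonzero.

\begin{corollary}\label{cor:1.4}
Let $B$ be a closed submanifold of any symplectic manifold, and let $c=\mathcal W_G$, $c_{HZ}$ or $c_{HZ}^\circ$.
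\begin{itemize}
\item[(i)] If $r=r(B)<\infty$, then $c(B_\varepsilon)\asymp\varepsilon^{r/(r-1)}$. Moreover, $c(B_\varepsilon)=O(\varepsilon^2)$ if and only if $B$ is nowhere coisotropic.
\item[(ii)] If $B$ contains a nonempty submanifold $O$ with $(T_xB)^\omega\subset T_xO$ for all $x\in O$, then $c(B_\varepsilon)\ge{\rm const}\cdot\varepsilon$. Otherwise $c(B_\varepsilon)=o(\varepsilon)$.
\item[(iii)] If $B$ is connected, $n$-dimensional and not Lagrangian, then $c(B_\varepsilon)=O(\varepsilon)$.
\end{itemize}
\end{corollary}

The almost existence theorem \cite{MaSc} turns these bounds into closed orbits.

\begin{corollary}\label{cor:1.5}
A set $K$ as in Theorem~\ref{th:1.2} has a neighborhood $U$ with the following property. In every thickening $\mathcal S\times(-1,1)\subset U$ of a closed hypersurface, almost every $\mathcal S\times\{t\}$ carries a closed characteristic that is contractible in $M$. In particular, the Weinstein conjecture holds in $U$.
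\end{corollary}

For magnetic flows we obtain the following.

\begin{corollary}\label{cor:1.6}
Let $\sigma$ be a closed two-form on a closed Riemannian manifold $Y$. Let $D_\varepsilon=\{|p|<\varepsilon\}\subset(T^*Y,\omega_{\rm can}+\pi^*\sigma)$, and let $c$ be as in Corollary~\ref{cor:1.4}. Then $c(D_\varepsilon)=o(\varepsilon)$ if and only if the zero set of $\sigma$ has empty interior. If the largest order of vanishing of $\sigma$ is $m<\infty$, with $m=0$ when $\sigma$ has no zeros, then $c(D_\varepsilon)\asymp\varepsilon^{(m+2)/(m+1)}$.
\end{corollary}

\begin{remark}\label{rm:1.7}
The hypothesis of Theorem~\ref{th:1.2} cannot be dropped. For $1\le k<n$, take a constant two-form on the torus $\mathbb T^{2n-k}$ whose kernel is $k$-dimensional and contains no nonzero rational vector. This torus is coisotropic in $\mathbb T^{2n-k}\times\R^k$ for a suitable constant symplectic form, and no function of the second factor has a nonconstant closed orbit. So all its neighborhoods have infinite $c_{HZ}$. On the other hand, we prove no upper bound for sets that contain coisotropic subsets. In particular, the finiteness problem for disk cotangent bundles \cite{Al} is not touched.

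The case $r=2$ of \eqref{e:1.3} contains the finiteness theorem of \cite{Lu} and its order $\varepsilon^2$, but not its exact constant. One might expect the leading coefficient in general to be the largest capacity of the linear models at the points of $B$, as it is for Lu's tubes. Example~\ref{ex:3.3} shows that this is false, even for symplectic $B$.
\end{remark}

Section 2 bounds the capacity by patching local displacements into a Hamiltonian loop. Its input from Floer theory is Theorem~\ref{th:2.1}. Section 3 contains the lower bounds. In Section 4 we prove the results above, and finally Theorem~\ref{th:2.1}.

\section{Hamiltonian loops and capacity estimates}

In Theorem~\ref{th:2.1} and Proposition~\ref{prop:2.2}, $M$ has no compact component and $W\subset M$ is open with compact closure. We write $\Ham_c(W)$ for the group generated by Hamiltonians with compact support in $W$. Recall that if $F_t$ and $G_t$ generate $\phi_t$ and $\psi_t$, then $F_t+G_t\circ\phi_t^{-1}$ generates $\phi_t\psi_t$, and $-F_t\circ\phi_t$ generates $\phi_t^{-1}$.

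\begin{theorem}\label{th:2.1}
There is $\hbar=\hbar(M,W)>0$ with the following property. Let $\lambda^\tau_t\in\Ham_c(W)$, $(\tau,t)\in[0,1]\times\R/\Z$, be a smooth family with $\lambda^0_t=\lambda^\tau_0={\rm id}$. Suppose that the loops $t\mapsto\lambda_t^\tau$ are generated by $L\in C_c^\infty([0,1]\times\R/\Z\times W)$ with $\max|L^\tau_t|<\hbar$. Then every $0$-admissible $H\in C_c^\infty(W)$ satisfies
\begin{equation}\label{e:2.1}
\int_0^1\max_M(H-L^1_t)\,dt\ge\max H.
\end{equation}
\end{theorem}

This is a local form of the length minimizing property of slow autonomous flows \cite{McSl,Sc,U2}. It is proved at the end of the paper.

The next proposition shows that local displacements suffice if the Poisson brackets of a partition of unity are not too large. Its proof is a curve shortening argument in the manner of Sikorav's trick (cf. \cite{Sc}), and the role of the brackets is as in \cite{EPZ}. Step 1 is a variant of an observation of Usher \cite{U4}.

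\begin{proposition}\label{prop:2.2}
Let $U\subset W$ be open and $e>0$. Suppose that $F_j\in C_c^\infty(W,[0,1])$ and $G^j\in C_c^\infty([0,1]\times W)$, $1\le j\le N$, satisfy
\[
\sum_jF_j\ge1\ \text{ on }U,\qquad |G^j_t|\le e\ \text{ on }U,\qquad \phi^1_{G^j}(\supp F_j)\cap U=\emptyset .
\]
Put $\Pi=\max_{i,j}\|\{F_i,F_j\}\|_{C^0}$. If $128N^3e<\hbar$ and $128N^3e\,\Pi\le1$, then
\[
c^\circ_{HZ}(U,M)\le128N^3e.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} {\it Making the displacements small everywhere.} Choose a smooth $\theta:\R\to(-2e,2e)$ with $\theta(x)=x$ for $|x|\le e$. The Hamiltonian $G^j-\theta\circ G^j$ vanishes on $U$, so its flow $\sigma_j^t$ fixes $U$ pointwise. The isotopy $\psi_j^t=(\sigma_j^t)^{-1}\phi^t_{G^j}$ is generated by $\theta\circ G^j_t\circ\sigma^t_j$, which is bounded by $2e$. Moreover, $\psi_j=\psi_j^1$ still moves $\supp F_j$ off $U$.

{\bf Step 2.} {\it The loop.} Put $a=8Ne$ and $g_j^t=\phi^t_{aF_j}$. We form a path from the identity out of $3N+1$ pieces, each of which multiplies the point already reached on the left. For $j=1,\dots,N$ in turn we use the three pieces
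\begin{equation}\label{e:2.2}
\psi_j^t,\qquad \psi_jg_j^{-t}\psi_j^{-1},\qquad \psi_j^{1-t}\psi_j^{-1}\qquad(0\le t\le1).
\end{equation}
Their net effect is $(g_j^1)^{-1}$, so we arrive at $(g_1^1\cdots g_N^1)^{-1}$. The last piece is $g_1^t\cdots g_N^t$, and it closes the loop.

The Hamiltonians of the first and third pieces in \eqref{e:2.2} are bounded by $2e$. That of the second is $-aF_j\circ\psi_j^{-1}$, which vanishes on $U$. That of the last piece is
\[
a\sum_jF_j\circ(g_1^t\cdots g_{j-1}^t)^{-1}.
\]
Since $\|F_j\circ g_i^{-t}-F_j\|_{C^0}\le a\Pi$, telescoping shows that on $U$ this is at least $a-a^2N^2\Pi\ge 6Ne$.

Run each piece in time $1/(3N+1)$, with a reparametrization that is constant near its ends and has speed at most $8N$. The Hamiltonian $L^1$ of the resulting smooth loop satisfies
\begin{equation}\label{e:2.3}
|L^1|\le b:=64N^3e,\qquad \int_0^1\inf_UL^1_t\,dt\ge6Ne-4Ne>0.
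\end{equation}
Replacing $\psi_j^t$ by $\psi_j^{\tau t}$ and $a$ by $\tau a$ contracts this loop through loops whose Hamiltonians satisfy $|L^\tau|\le b<\hbar$.

{\bf Step 3.} {\it Conclusion.} Suppose that $H\in C_c^\infty(U)$ is $0$-admissible and $\max H>2b$. Outside $U$ we have $H-L_t^1\le b<\max H-b$. Hence
\[
\max_M(H-L^1_t)\le\max H-\inf_UL_t^1 .
\]
By \eqref{e:2.3} this contradicts \eqref{e:2.1}.
\end{proof}

We also use Schlenk's stabilization argument \cite{Sc}.

\begin{lemma}\label{lem:2.3}
For any $M$, any open $U\subset M$ and any $\delta>0$,
\[
c^\circ_{HZ}(U,M)\le c^\circ_{HZ}\bigl(U\times S^1\times(-\delta,\delta),M\times T^*S^1\bigr).
\]
\end{lemma}

\begin{proof}
Let $(\vartheta,y)$ be the coordinates on $T^*S^1$, and let $\zeta\in C_c^\infty((-\delta,\delta),[0,1])$ equal $1$ near $0$. If $H$ is $0$-admissible, so is $H(x)\zeta(y)$. Indeed, along a contractible orbit of period less than $1$, the coordinate $y$ is constant. Then $x$ follows $\zeta(y)X_H$, so it is constant too. Finally, $\vartheta$ has constant speed and winding number zero.
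\end{proof}

\section{Poisson brackets and symplectic boxes}

Suppose that functions $g_1,\dots,g_m$ have been given positive integer weights $w_1,\dots,w_m$. A \emph{monomial} is any iterated Poisson bracket of the $g_i$, including the $g_i$ themselves. Its weight is the sum of the weights of its entries. By the Jacobi identity, it is a linear combination of nested brackets with the same entries. The induction below, which straightens one function at a time, is in the spirit of Fefferman and Phong \cite{FP}.

\begin{lemma}\label{lem:3.1}
Let $g_1,\dots,g_m$ be smooth near $0\in\R^{2n}$, and let $r$ be a positive integer. Suppose that all monomials of weight less than $r$ vanish at $0$. Then there are Darboux coordinates $(q_j,p_j)$ centered at $0$, numbers $a_j\in(0,r/2]$ and $C>0$ such that, for all small $s>0$,
\begin{equation}\label{e:3.1}
|g_i|\le Cs^{r-w_i}\quad\text{on the box}\quad\{|q_j|\le s^{a_j},\ |p_j|\le s^{r-a_j},\ 1\le j\le n\}.
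\end{equation}
This box contains a symplectic ball of capacity $\pi s^r$.
\end{lemma}

\begin{proof}
The box is linearly symplectomorphic to $[-s^{r/2},s^{r/2}]^{2n}$, which gives the last assertion. The estimate \eqref{e:3.1} is trivial when $w_i\ge r$. We use induction on $n$, the case $n=0$ being clear.

Suppose first that all monomials of weight less than $r/2$ have zero differential at $0$. Take every $a_j=r/2$. Then $g_i=O(s^r)$ on the box if $w_i<r/2$, and $g_i=O(s^{r/2})$ if $r/2\le w_i<r$. This proves \eqref{e:3.1}.

Otherwise, let $w<r/2$ be the least weight of a monomial $g$ with $dg(0)\ne0$. Choose Darboux coordinates $(q,p,z)\in\R\times\R\times\R^{2n-2}$ with $p=g$. Add $p$ and $q$ to the family, with weights $w$ and $r-w$.

The hypothesis still holds for the enlarged family. To see this, consider a monomial of weight less than $r$. It contains $q$ at most once, because $2(r-w)>r$. If it does not contain $q$, it is an old monomial. If it contains $q$, it is either $q$ itself or $\pm\{m_1,m_2\}$, where $m_1$ is an old monomial of weight less than $w$. In the latter case $dm_1(0)=0$. So in each case it vanishes at $0$.

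Define the \emph{order} of a monomial to be $r$ minus its weight, and the order of a product of monomials to be the sum of their orders. Let $\mathcal A^u$ be the real span of the products of order $u$ in the enlarged family. If $u>0$, such a product has a factor of positive order, so all elements of $\mathcal A^u$ vanish at $0$. By the Leibniz rule,
\[
\{\mathcal A^u,\mathcal A^v\}\subset\mathcal A^{u+v-r},\qquad
\partial_q\mathcal A^u\subset\mathcal A^{u-w},\qquad
\partial_p\mathcal A^u\subset\mathcal A^{u-(r-w)},
\]
since $\partial_q=\{p,\cdot\}$ and $\partial_p=-\{q,\cdot\}$. Therefore the bracket in the variables $z$ alone,
\[
\{F,G\}'=\{F,G\}-\partial_pF\,\partial_qG+\partial_qF\,\partial_pG,
\]
also maps $\mathcal A^u\times\mathcal A^v$ into $\mathcal A^{u+v-r}$. This bracket commutes with restriction to $q=p=0$. It follows that the functions
\[
g_{ikl}(z)=\partial_q^k\partial_p^lg_i(0,0,z)\qquad(k+l<r),
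\]
with weights $w_i+kw+l(r-w)$, satisfy the hypothesis of the lemma on $\R^{2n-2}$.

Take the box in $z$ given by induction, and let $|q|\le s^w$ and $|p|\le s^{r-w}$. In the Taylor expansion of $g_i$ in $(q,p)$, each term $q^kp^lg_{ikl}(z)$ is $O(s^{r-w_i})$. The remainder is $O((|q|+|p|)^r)=O(s^r)$. This proves \eqref{e:3.1}.
\end{proof}

The next lemma begins with Krener's maximal rank argument \cite{Kr}.

\begin{lemma}\label{lem:3.2}
We have $T(f)>0$ if and only if $K$ contains a nonempty submanifold to which all $X_{f_i}$ are tangent. In this case $\mathcal W_G(U_\varepsilon)\ge\gamma\varepsilon$ for some $\gamma>0$ and all small $\varepsilon$.
\end{lemma}

\begin{proof}
Clearly $T(x)>0$ at every point of such a submanifold. Conversely, let $T(x)>0$. The maps
\[
(t_1,\dots,t_m)\mapsto\phi_{f_{i_m}}^{t_m}\circ\cdots\circ\phi_{f_{i_1}}^{t_1}(x),\qquad \sum|t_j|<T(x),
\]
take values in $K$. Among all of them choose a map and a point at which the rank is maximal. The rank is constant nearby, so the local image is a submanifold $O\subset K$. Each $X_{f_i}$ is tangent to $O$, since otherwise composing with its flow would increase the rank.

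As $f_i|_O=0$, the field $X_{f_i}$ lies in the kernel of $\omega|_O$. Pass to an open subset of $O$ on which this kernel has constant rank, and then to a leaf of the kernel foliation. We may thus assume that $O$ is isotropic. In suitable local Darboux coordinates $(q,p,z)$ we then have $O=\{p=0,\,z=0\}$. Tangency gives $\partial_zf=0$ along $O$, so $|f|\le C(|p|+|z|^2)$. Thus $U_\varepsilon$ contains
\[
\{|q|<\gamma',\ |p|<\gamma'\varepsilon,\ |z|^2<\gamma'\varepsilon\}
\]
for some $\gamma'>0$. Rescaling $q$ and $p$ shows that this set has Gromov width at least $\gamma\varepsilon$.
\end{proof}

We end the section with the example announced in Remark~\ref{rm:1.7}.

\begin{example}\label{ex:3.3}
Let $M=\mathbb T^3\times\mathbb T^3\times\C^2$, where $\mathbb T=\R/\Z$, with coordinates $(q,b,z)$ and the form $db\wedge dq+\omega_{\rm std}$. Let $\mu(z)\in\R^3$ have the components $\pi\langle\sigma_iz,z\rangle$, where the $\sigma_i$ are the Pauli matrices. Then $|\mu(z)|=\pi|z|^2$. Choose a smooth $v:\mathbb T^3\to\R^3$ with $|v|<1$ and $v(b)=b$ for $|b|\le2/5$, and put
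\[
h=\pi|z|^2+v(b)\cdot\mu(z),\qquad U_\varepsilon=\{h<\varepsilon^2\}.
\]
This is a tube around the symplectic submanifold $\{z=0\}$. Its linear model at $(q,b)$ is the product of $\R^6$ and an ellipsoid, and has capacity $\varepsilon^2/(1+|v(b)|)\le\varepsilon^2$. We claim that nevertheless
\begin{equation}\label{e:3.2}
c_{HZ}(U_\varepsilon)\ge\tfrac54\varepsilon^2\quad\text{for all small }\varepsilon.
\end{equation}

Let $g(b)=\varepsilon^2g_0(|b|)$, where $g_0$ is smooth and nondecreasing, vanishes on $[0,1/5]$ and equals $1$ on $[2/5,\infty)$. Consider a closed orbit of $h+g$ in $\{h+g<\varepsilon^2\}$ of period $\tau<5/4$. Along it $b$ is constant and $|b|<2/5$. The velocity $\dot q=\mu(z)+\nabla g(b)$ is $O(\varepsilon^2)$, so for small $\varepsilon$ its mean must vanish.

If $z=0$, the orbit is therefore constant. If $z\ne0$ and $b=0$, then $\dot q$ is a nonzero constant, which is impossible. If $z\ne0$ and $b\ne0$, write $z=z_++z_-$ according to the eigenlines of $\sum b_i\sigma_i$. These components rotate with frequencies $1\pm|b|$, and there are three cases.
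\begin{itemize}
\item If both are nonzero, then $2|b|\tau\in\Z$, so $\tau>5/4$.
\item If $z=z_+$, then $\dot q$ is a positive multiple of $b$.
\item If $z=z_-$, then $\dot q=0$ requires $\nabla g(b)\neq 0$. So $|b|>1/5$, and $\tau\ge1/(1-|b|)>5/4$.
\end{itemize}
All three are impossible. Composing $h+g$ with decreasing cutoff functions of slope at most $5/4$ in absolute value now gives \eqref{e:3.2}.
\end{example}

\section{Proof of Main Results}

Whenever we prove an upper bound, $K$ contains no compact component of $M$. Such a component would be coisotropic, and its points would have infinite type and exit time. We discard the components that miss $K$, and delete a point outside $K$ from each remaining compact component. By \eqref{e:1.1} this is harmless. So we assume that $M$ has no compact component, and we fix a relatively compact open neighborhood $W$ of $K$.

\medskip\noindent{\bf Proof of Theorem~\ref{th:1.2}.}\quad
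The first two paragraphs recall Usher's theory of the rigid locus \cite{U3,U4}. For $\phi\in\Ham_c(W)$, let $\|\phi\|$ be the infimum of $\max|G|$ over all $G\in C_c^\infty([0,1]\times W)$ that generate $\phi$. This defines a bi-invariant pseudometric. The closure $\Sigma$ of the stabilizer of $K$ is therefore a subgroup. The set
\[
R=\bigcap_{\phi\in\Sigma}\phi^{-1}(K)
\]
is a closed $\Sigma$-invariant subset of $K$.

Each $x\in W\setminus R$ has an open neighborhood $V$ with $\phi(V)\cap K=\emptyset$ for some $\phi\in\Sigma$. Then $\phi\Ham_c(V)\phi^{-1}$ stabilizes $K$, so $\Ham_c(V)\subset\Sigma$. By Banyaga's fragmentation lemma \cite{Ba}, these groups generate $\Ham_c(W\setminus R)$, which thus lies in $\Sigma$. A function $F\in C_c^\infty(W)$ that vanishes on $R$ is a uniform limit of functions in $C_c^\infty(W\setminus R)$. Hence its flow lies in $\Sigma$ and preserves $R$. Cutting off near $K$ gives the same invariance for $F\in C_c^\infty(M)$ vanishing on $R$. So $R$ is coisotropic, and by hypothesis it is empty.

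We can therefore choose $F_1,\dots,F_N\in C_c^\infty(W,[0,1])$ with $\sum F_j\ge1$ near $K$, and $\phi_j\in\Sigma$ with $\phi_j(\supp F_j)\cap K=\emptyset$. Given $e>0$, write $\phi_j=\sigma_j\psi_j$ with $\sigma_j(K)=K$ and $\|\psi_j\|<e$. Then $\psi_j(\supp F_j)$ misses $K$, and hence misses a neighborhood $U$ of $K$. The numbers $N$ and $\Pi$ do not depend on $e$. For small $e$ and $U$, Proposition~\ref{prop:2.2} gives $c_{HZ}^\circ(U,M)\le128N^3e$.

For the last assertion, suppose that $S\subset K$ is nonempty, closed and coisotropic. By Baire's theorem there is an open set $V$ such that $S\cap V$ is nonempty and lies in one of the given submanifolds $B$. Take $x\in S\cap V$. Since $B$ is not coisotropic at $x$, there are $F,G\in C_c^\infty(V)$ vanishing on $B$ with $\{F,G\}(x)\ne0$. Both vanish on $S$. The flow of $F$ preserves $S$, so $\{F,G\}=0$ on $S$, a contradiction.\hfill$\Box$

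\medskip\noindent{\bf Proof of Theorem~\ref{th:1.3}.}\quad
By \eqref{e:1.1} it suffices to bound $\mathcal W_G$ from below and $c^\circ_{HZ}$ from above.

{\bf Step 1.} {\it The lower bounds.} Part (iii) is Lemma~\ref{lem:3.2}. If $r(x)\ge l\ge2$ at some $x\in K$, apply Lemma~\ref{lem:3.1} at $x$ to the $f_i$, with all weights $1$ and with $l$ in place of $r$. Taking $s$ to be a small multiple of $\varepsilon^{1/(l-1)}$, we get
\begin{equation}\label{e:4.1}
\mathcal W_G(U_\varepsilon)\ge\gamma\,\varepsilon^{l/(l-1)}
\end{equation}
for some $\gamma>0$. This gives both lower bounds in (i).

For the upper bounds, we multiply the $f_i$ by a cutoff function in $C_c^\infty(W,[0,1])$ equal to $1$ near $K$ whenever we form their flows. A \emph{word} is a composition of these flows as in \eqref{e:1.2}. A word with $\sum|t_j|<T$ is the time-one map of some $G\in C_c^\infty([0,1]\times W)$ with
\begin{equation}\label{e:4.2}
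|G_t|\le2T|f|.
\end{equation}

{\bf Step 2.} {\it The upper bound in} (i). Let $x\in K$ and $l=r(x)\le r$. There are an index $i$, a nested bracket $g$ of length $l-1$, a number $\gamma>0$ and a small neighborhood $V$ of $x$ on which $|\{g,f_i\}|\ge2\gamma$. The field $X_g$ is the corresponding iterated Lie bracket of the $X_{f_j}$. By the usual formula for commutators of flows (cf. \cite{NSW}), there are words $\Phi_s$ of total time $O(s)$ such that, uniformly on $V$,
\[
f_i\circ\Phi_s=f_i+s^{l-1}\{g,f_i\}+O(s^l).
\]
Take $s=(4\varepsilon/\gamma)^{1/(l-1)}$. For small $\varepsilon$ we get $|f_i\circ\Phi_s|\ge2\varepsilon$ on $V\cap U_{2\varepsilon}$. So $\Phi_s$ moves $V\cap U_{2\varepsilon}$ off $U_\varepsilon$. By \eqref{e:4.2}, it is generated by a Hamiltonian that is $O(s\varepsilon)=O(\varepsilon^{r/(r-1)})$ on $U_\varepsilon$.

Cover $K$ by finitely many such sets $V_1,\dots,V_N$, and choose $\chi_j\in C_c^\infty(V_j,[0,1])$ with $\sum\chi_j\ge1$ near $K$. Let $\zeta\in C_c^\infty((-4,4),[0,1])$ equal $1$ on $[0,1]$, and put
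\[
F_j=\chi_j\cdot\zeta(|f|^2/\varepsilon^2).
\]
The $F_j$ have their second factor in common, and its differential is $O(1/\varepsilon)$. Hence $\Pi=O(1/\varepsilon)$. With $e=O(\varepsilon^{r/(r-1)})$ we have $e\to0$ and $e\Pi\to0$. Proposition~\ref{prop:2.2} now gives the upper bound in \eqref{e:1.3}.

{\bf Step 3.} {\it Proving} (ii). Fix a finite $T>T(f)$. Each point of $K$ has a neighborhood whose closure is moved off $K$ by a word of total time less than $T$. The number of neighborhoods needed to cover $K$ depends on $T$. To keep it out of the estimate, we shall run many words at once over disjoint arcs of an auxiliary circle.

A fine triangulation gives a refinement of this cover by finitely many relatively compact open sets $V_{a\nu}\subset W$, $0\le a\le2n$, whose closures are pairwise disjoint for each fixed $a$. Let $G^{a\nu}$ be a Hamiltonian as in \eqref{e:4.2} whose time-one map moves $\overline{V}_{a\nu}$ off $K$. Choose $\chi_a\in C_c^\infty(\bigcup_\nu V_{a\nu},[0,1])$ with $\sum\chi_a\ge1$ near $K$.

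Cover $S^1$ by two open arcs $I_1,I_2$, neither of them dense. Choose $\kappa_i\in C_c^\infty(I_i,[0,1])$ with $\kappa_1+\kappa_2\ge1$, and $\zeta\in C_c^\infty((-1,1),[0,1])$ equal to $1$ near $0$. On $M\times T^*S^1$ we use the $N=4n+2$ functions
\[
F_{ai}(x,\vartheta,y)=\chi_a(x)\kappa_i(\vartheta)\zeta(y).
\]

Fix $(a,i)$. Choose pairwise disjoint closed arcs $I'_\nu\subset S^1$, and vector fields $v_\nu(\vartheta)\partial_\vartheta$ whose time-one maps send $I_i$ into $I'_\nu$. Choose $\mu_\nu\in C_c^\infty(W,[0,1])$ equal to $1$ on $V_{a\nu}$, and $b_\nu\in C^\infty(S^1,[0,1])$ equal to $1$ near $I'_\nu$, each family having disjoint supports. Let $G$ be the concatenation, with reparametrizations of speed at most $4$, of
\[
G'=y\sum_\nu\mu_\nu(x)v_\nu(\vartheta)\qquad\text{and then}\qquad
G''_t=\sum_\nu b_\nu(\vartheta)G_t^{a\nu}(x).
\]
On $V_{a\nu}\times I_i\times\R$, the first flow fixes $x$ and brings $\vartheta$ into $I'_\nu$. The second then fixes $(\vartheta,y)$ and moves $x$ by the flow of $G^{a\nu}$. So $\phi^1_G(\supp F_{ai})$ is a compact set disjoint from $K\times T^*S^1$. We cut $G$ off for large $|y|$, away from the trajectories of $\supp F_{ai}$.

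None of these choices involves $\varepsilon$. Hence neither $\Pi$ nor the constant $\hbar$ of a region containing all the supports depends on $\varepsilon$. Put $\widehat U=U_\varepsilon\times S^1\times(-\varepsilon^2,\varepsilon^2)$. On $\widehat U$ we have $|G'|=O(\varepsilon^2)$ and $|G''|\le2T\varepsilon$. For small $\varepsilon$, Proposition~\ref{prop:2.2} thus applies to $\widehat U$ with $e=8T\varepsilon$. With Lemma~\ref{lem:2.3} it gives
\[
c^\circ_{HZ}(U_\varepsilon,M)\le1024(4n+2)^3\,T\varepsilon .
\]
Letting $T\to T(f)$ proves (ii).\hfill$\Box$

\medskip\noindent{\bf Proof of Corollaries~\ref{cor:1.4} and \ref{cor:1.6}.}\quad
Replace $M$ by a tube $B_{2\varepsilon_0}$. The inclusions of smaller tubes are homotopy equivalences, so $c^\circ_{HZ}(B_\varepsilon)=c^\circ_{HZ}(B_\varepsilon,M)$. Embed the normal bundle isometrically in $B\times\R^k$, and compose with the inverse of the normal exponential map. This gives $f:M\to\R^k$ with $U_\varepsilon=B_\varepsilon$.

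The $f_i$ locally generate the ideal of $B$, so $r(f)=r(B)$ by the Leibniz rule. Also, the $X_{f_i}(x)$ span $(T_xB)^\omega$. In particular, $r(x)=2$ exactly when $B$ is not coisotropic at $x$. Parts (i) and (ii) of Corollary~\ref{cor:1.4} now follow from Theorem~\ref{th:1.3}, \eqref{e:4.1} and Lemma~\ref{lem:3.2}.

For (iii), note that $T(x)$ is upper semicontinuous, so $Z=\{x\in B\mid T(x)=\infty\}$ is closed. It is invariant under the flows of the $f_i$, whose vector fields span an $n$-dimensional space at each point. Hence $Z$ is open in $B$, and $B$ is Lagrangian along $Z$. Therefore $Z=\emptyset$. By compactness $T(f)<\infty$, and Theorem~\ref{th:1.3}(ii) applies.

In Corollary~\ref{cor:1.6}, the ideal of the zero section is locally generated by the momenta $p_i$. Up to sign, their nested brackets of length $l\ge2$ are the derivatives of order $l-2$ of the coefficients of $\sigma$. Thus $r=m+2$. A submanifold $O$ as in Corollary~\ref{cor:1.4}(ii) is precisely an open subset of $Y$ on which $\sigma=0$.\hfill$\Box$

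\medskip\noindent{\bf Proof of Theorem~\ref{th:2.1}.}\quad
We work below the energy of sphere bubbles, as in \cite{Ke2,U1}. All curves will lie in a fixed compact set. So the standard results on transversality, compactness, gluing and orientations apply \cite{FH,FHS,McSa,Sa}. The usual cancellation by the circle action is replaced by a count modulo a large prime.

{\bf Step 1.} {\it The constant $\hbar$.} By Sard's theorem there is a smooth $\rho:M\to[0,4]$ that vanishes on $W$, equals $4$ outside a compact set, and has no critical value in $[1,3]$. Put $S=\{1\le\rho\le3\}$, and cover $\{\rho\le3\}$ by finitely many Darboux balls. Fix $\eta>0$ so small that $\eta\rho$ has no nonconstant $1$-periodic orbit and its Hessian has norm less than $1$ in these balls. Fix a compatible almost complex structure $J_0$. Fix also a smooth nondecreasing function $\beta$ with $\beta(s)=0$ for $s\le0$ and $\beta(s)=1$ for $s\ge1$.

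On $\C$ we write $z=e^{2\pi(s+it)}$, and use a conformal metric equal to $ds^2+dt^2$ for $s\ge0$. Let $A=P\,ds+Q\,dt$ be a one-form on $\C$ with values in $C^\infty(M)$, and let $J_z$ be a family of compatible almost complex structures. We consider maps $u:\C\to M$ satisfying
\begin{equation}\label{e:4.3}
\partial_su-X_P(u)+J_z\bigl(\partial_tu-X_Q(u)\bigr)=0,
\end{equation}
with energy $E(u)=\int|\partial_su-X_P(u)|^2\,ds\,dt$. The following confinement argument is close to one in \cite{U1}.

\begin{claim}\label{cl:4.1}
There is $\hbar>0$ with the following property. Suppose that on $S$ we have $J_z=J_0$ and $A=-\beta(s)\eta\rho\,dt+\Theta$, where $\Theta$ is supported over $\{s<0\}$ and is sufficiently $C^2$-small. Then no solution of \eqref{e:4.3} with $E(u)<\hbar$ meets $\{\rho=2\}$.
\end{claim}

\begin{proof}
All constants below depend only on the choices just made. Let $\theta\in C_c^\infty((1,3),[0,1])$ equal $1$ on $[3/2,5/2]$. Put $g=\theta\circ\rho\circ u$ and $E'=E(u)+\|\Theta\|_{C^1}^2$. Since $X_\rho$ preserves $\rho$, we have $\int|dg|^2\le CE'$.

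Let $s\ge1$ and $g(s,\cdot)\not\equiv0$. If the loop $u(s,\cdot)$ stays in $S$, then $\int|\partial_tu-X_Q|^2dt\ge C^{-1}$, because $X_{\eta\rho}$ has no $1$-periodic orbit in the compact set $S$. If the loop leaves $S$, the same bound holds, because $\rho$ changes by a definite amount along it inside $S$. Hence $\int_{s\ge1}g^2\le CE'$. The Poincar\'e inequality on the disk $\{s\le2\}$ extends this to $\int_\C g^2\le CE'$.

So the preimage of $S'=\{3/2\le\rho\le5/2\}$ has area at most $CE'$. Consequently, so does the part of the graph of $u$ in $\C\times S'$, with a larger $C$. This graph is properly embedded, and is holomorphic for the almost complex structure on $\C\times S$ determined by $J_0$ and $A$. That structure is tamed by $\omega$ plus a large multiple of the area form of $\C$. It has bounded geometry, since the data are independent of $s$ for $s\ge1$. If $u$ meets $\{\rho=2\}$, the monotonicity lemma \cite{Si} bounds the area of this part of the graph below by a positive constant. This is impossible for small $E'$.
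\end{proof}

We decrease $\hbar$ so that every nonconstant $J$-holomorphic sphere in $\{\rho\le3\}$ has area greater than $\hbar$, for all $J$ in a fixed $C^\infty$-neighborhood of $J_0$. All almost complex structures below lie in this neighborhood and equal $J_0$ on $\{\rho\ge1\}$. The constant $\hbar$ depends on neither $H$ nor $L$.

{\bf Step 2.} {\it Passing to a Morse function.} Suppose that \eqref{e:2.1} fails; then $H\ne0$. We flatten $H$ as in \cite{Sc,U2}. Its critical values form a compact set of measure zero. So there is a smooth function $h$, uniformly as close to the identity on $[0,\max H]$ as we wish, with $h(0)=0$, $0\le h'<1$, and $h'=0$ near these values. The function $h\circ H$ has no nonconstant contractible $1$-periodic orbit, and its Hessian vanishes at all of its critical points.

Add to $h\circ H-\eta\rho$ a $C^\infty$-small function supported in $\{\rho<1\}$, so that the result $H'$ is Morse on $\{\rho\le3\}$. Let $p$ be a global maximum of $H'$. For sufficiently close approximations, $p\in W$ and
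\begin{equation}\label{e:4.4}
\int_0^1\max_M(H'-L^1_t)\,dt<H'(p).
\end{equation}

Moreover, all contractible $1$-periodic orbits of $H'$ in $\{\rho\le3\}$ are constant. Indeed, as the added function tends to zero, such orbits accumulate at critical points of $h\circ H-\eta\rho$. Near these points the Hessians have norm less than $2$, so Yorke's estimate \cite{Y} excludes nonconstant orbits. The same bound on the Hessians shows that the constant orbits of $H'$, and of $H'/\ell$ for any $\ell\ge1$, are nondegenerate. Their Conley-Zehnder indices are determined in the usual way by the Morse index $i(x)$. They all lie in $\{\rho<1\}$.

{\bf Step 3.} {\it Floer trajectories.} By a \emph{trajectory} we mean a nonconstant solution $v:\R\times\R/\Z\to\{\rho\le2\}$ of
\[
\partial_sv+J_t(\partial_tv-X_{H'}(v))=0
\]
with $E(v)<\hbar$, converging to critical points $x$ and $y$ as $s\to-\infty$ and $s\to+\infty$. It extends to a sphere, and
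\begin{equation}\label{e:4.5}
E(v)=\omega(v)+H'(x)-H'(y),\qquad {\rm ind}(v)=i(x)-i(y)+2c_1(v).
\end{equation}

\begin{claim}\label{cl:4.2}
There are an odd prime $\ell$ and a family $J_t$ with $J_{t+1/\ell}=J_t$ such that every trajectory has index at least $1$. Furthermore, every trajectory $v$ with $\omega(v)\ne0$ is regular, and its rotations $v_j(s,t)=v(s,t+j/\ell)$, $j\in\Z/\ell$, are distinct modulo translation in $s$.
\end{claim}

\begin{proof}
Call $v$ \emph{symmetric} if $v_1=v$. In this case $\bar v(s,t)=v(s/\ell,t/\ell)$ is a Floer trajectory for $H'/\ell$ and $J_{t/\ell}$, of energy less than $\hbar/\ell$. As $\ell\to\infty$ and $J_{t/\ell}\to J_0$, the mean value inequality gives $\sup|d\bar v|\to0$, uniformly over all such $\bar v$.

Fix a large prime $\ell$, and consider only families close to $J_0$. Then all loops $\bar v(s,\cdot)$ are short, so the sphere $\bar v$ is null-homotopic. Hence $\omega(v)=c_1(v)=0$ and ${\rm ind}(v)={\rm ind}(\bar v)$. For generic $J_t$ every $\bar v$ is regular \cite{FHS}, so this index is at least $1$. We shall not need $v$ itself to be regular.

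Now let $v$ be nonsymmetric and $j\ne0$. Then $v_j$ is not a translate of $v$. A nonzero translation would make $v$ periodic in $s$, and $v_j=v$ would make $v$ symmetric because $\ell$ is prime. We assert that the closed set
\[
Z_j=\{(s,t)\mid v(s,t)\in\overline{v_j(\R,t)}\}
\]
has empty interior. The zeros of $\partial_sv$ and $\partial_sv_j$ are isolated \cite{FHS}, and $(s,t)\mapsto(v_j(s,t),t)$ is an immersion away from the latter. If $Z_j$ had an interior point, Baire's theorem would therefore give an open set on which $v(s,t)=v_j(a(s,t),t)$ for a smooth function $a$. The two Floer equations then yield
\[
(\partial_sa-1)\,\partial_sv_j+\partial_ta\,J_t\partial_sv_j=0.
\]
So $a=s+{\rm const}$ locally, and unique continuation makes $v_j$ a translate of $v$. This contradiction proves the assertion.

By \cite[Theorem 4.3]{FHS}, the points $(s,t)$ at which $\partial_sv\ne0$, $v(s,t)\neq x,y$ and $v(s,t)\notin v(\R\setminus\{s\},t)$ form an open dense set. We have shown that it remains open and dense when the $Z_j$, $j\neq0$, are removed. At a remaining point, take a variation of $J$ supported near $(t,v(s,t))$ and make it $1/\ell$-periodic. The added copies do not meet the graph of $v$. Such points exist with $v(s,t)\in\{\rho<1\}$, since the limits of $v$ lie there.

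The transversality proof of \cite[Theorem 5.1]{FHS} therefore works within the class of $1/\ell$-periodic families. For a generic such family, all nonsymmetric trajectories are regular, and so have index at least $1$. Trajectories with $\omega(v)\ne0$ are nonsymmetric, and the claim follows.
\end{proof}

{\bf Step 4.} {\it A moduli space of planes.} The path $(\lambda^\tau_t)^{-1}\phi^t_{H'}$ is generated by
\[
Q^\tau_t=(H'-L^\tau_t)\circ\lambda^\tau_t,
\]
and $Q^0_t=H'$. Put $\sigma(s)=\tau(1-\beta(s-1))$. Let $P_{s,t}$ be the Hamiltonian, supported in $W$, that generates $s\mapsto(\lambda_t^{\sigma(s)})^{-1}$. Define
\[
A^\tau=P\,ds+\beta(s)Q^{\sigma(s)}_t\,dt+\Theta^\tau,
\]
where $\Theta^\tau$ is a small perturbation supported in $\{s<0\}\times\{\rho<3\}$, with $\Theta^0=0$. Choose $J_z$ equal to $J_t$ for $s\ge3$. Then \eqref{e:4.3} is the equation of Step 3 for $s\geq3$, and Claim~\ref{cl:4.1} applies.

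The curvature of $P\,ds+Q\,dt$ is $\partial_sQ-\partial_tP+\{P,Q\}$. For $s\ge1$, the two components of $A^\tau$ generate the partial derivatives of the family $(\lambda_t^{\sigma(s)})^{-1}\phi_{H'}^t$. So there the curvature is locally constant on $M$. It vanishes outside $W$, and hence everywhere, as $M$ has no compact component. For $0\le s\le1$ it equals $\beta'(s)Q^\tau_t$. By Stokes' theorem, a solution $u$ converging to a critical point $x$ as $s\to\infty$ satisfies
\begin{equation}\label{e:4.6}
E(u)=\omega(u)+\iint\beta'(s)Q^\tau_t(u)\,ds\,dt-H'(x)+O(\|\Theta^\tau\|_{C^1}).
\end{equation}
Its index is $2n-i(x)+2c_1(u)$.

Let $\mathcal M$ be the space of pairs $(\tau,u)$ such that $u$ solves \eqref{e:4.3} for $A^\tau$, converges to $p$, and has $\omega(u)=c_1(u)=0$. For these pairs \eqref{e:4.6} gives
\begin{equation}\label{e:4.7}
E(u)\le\int_0^1\max_M(H'-L^\tau_t)\,dt-H'(p)+O(\|\Theta^\tau\|_{C^1})<\hbar,
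\end{equation}
once $\Theta$ is small. So these maps lie in $\{\rho<2\}$ by Claim~\ref{cl:4.1}, and no spheres bubble off. By \eqref{e:4.4}, $\mathcal M$ has no point with $\tau=1$.

At $\tau=0$, \eqref{e:4.7} forces $E(u)=0$, so $u\equiv p$. This solution is regular. Its index is zero, and the same energy identity, applied to the negative definite quadratic part of $H'$ at $p$, shows that the linearized operator has no kernel.

For generic $\Theta$, all parametrized moduli spaces of planes in $\{\rho\le2\}$ are regular over $0<\tau\le1$ (cf. \cite[Section 8.3]{McSa}). In particular, these planes have index at least $-1$. Also, $\mathcal M$ is an oriented one-manifold whose only boundary point is $(0,p)$.

{\bf Step 5.} {\it Counting the ends.} Every sequence in $\mathcal M$ has a subsequence converging to a plane $u$ followed by $m\ge0$ trajectories, the last of which ends at $p$. The orbits at which breaking occurs are contractible, and hence constant. The indices of the pieces add up to zero. If the limit has $\tau=0$, its total energy is zero, so $m=0$. Otherwise, by Claim~\ref{cl:4.2}, either $m=0$, or $m=1$ with $u$ of index $-1$ and a single trajectory $v$ of index $1$.

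Let $\mathcal B$ be the set of all such broken configurations $(\tau,u,[v])$ in $\{\rho\le2\}$ with $\omega(u)+\omega(v)=0$. Here $v$ runs from the limit $x$ of $u$ to $p$, and is taken modulo translation. By \eqref{e:4.5} and \eqref{e:4.6}, the total energy of such a configuration obeys \eqref{e:4.7}. Since $p$ is a global maximum, \eqref{e:4.5} gives
\[
\omega(v)=E(v)+H'(p)-H'(x)>0.
\]
So $v$ is regular by Claim~\ref{cl:4.2}. The same index count excludes further breaking, and therefore $\mathcal B$ is finite. By the gluing theorem, its elements correspond bijectively to the ends of $\mathcal M$.

The group $\Z/\ell$ acts on $\mathcal B$ by rotating $v$, and this action is free by Claim~\ref{cl:4.2}. The sign of an end is, up to a universal sign, the product of the signs of $(\tau,u)$ and $v$. The sign of $v$ is that of the isomorphism which $v$ induces between the orientation lines of $x$ and $p$. Rotation acts on these lines compatibly with this isomorphism, and it acts trivially because $\ell$ is odd. Hence the signed number of ends of $\mathcal M$ is divisible by $\ell$. But this number is $\pm1$, since $\mathcal M$ has exactly one boundary point. This contradiction proves \eqref{e:2.1}.\hfill$\Box$

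\end{document}
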